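\documentclass[10pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{dem}{\noindent{\bf Proof}: }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\title{One-ended minimal hypersurfaces in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} For every $n\geq 3$ we construct a connected, properly embedded minimal hypersurface of $\R^{n+1}$ which lies in a half-space and in no slab. It has bounded curvature and only one end. In particular, the half-space theorem fails in $\R^4$ even for hypersurfaces with one end. The volume growth can be made arbitrarily close to Euclidean, and we prove that it cannot be Euclidean.

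\medskip

{\bf R\'esum\'e.} Pour tout $n\geq 3$, nous construisons une hypersurface minimale connexe, proprement plong\'ee dans $\R^{n+1}$, dont l'enveloppe convexe ferm\'ee est un demi-espace. Elle est de courbure born\'ee et n'a qu'un seul bout. Sa croissance de volume peut \^etre arbitrairement proche de la croissance euclidienne, sans pouvoir l'atteindre.

\section{Introduction and statement of results}

A connected, properly immersed minimal surface of $\R^3$ which stays on one side of a plane is a plane. This is the half-space theorem of D. Hoffman and W. Meeks \cite{HM}. It is false in $\R^{n+1}$ for $n\geq3$, because the $n$-catenoid lies in a slab. What holds in all dimensions is the convex hull theorem of \cite{HM}: the closed convex hull of a properly immersed minimal hypersurface without boundary is a hyperplane, a slab, a half-space or the whole space.

\medskip

The hyperplane, the $n$-catenoid and the product of a helicoid with $\R^{n-2}$ realize three of these four cases. We know of no earlier connected, properly embedded example whose convex hull is a half-space. This leaves two questions about connected, properly embedded minimal hypersurfaces contained in a half-space. Are they always contained in a slab? In $\R^4$, are they flat as soon as they have only one end? The second question is specific to $\R^4$, since for $n\geq4$ the product of the $3$-catenoid with $\R^{n-3}$ has one end.

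\medskip

Two recent rigidity results bear on these questions. T. Colding and W. Minicozzi \cite{CM} proved that confinement to a slab forces Euclidean volume growth, and obtained a weaker doubling estimate in a half-space. S. Aryan and A. McWeeney \cite{AM2} proved that a complete, connected, embedded minimal hypersurface $M$ of bounded curvature in a half-space of $\R^4$ is a hyperplane if $H_2(M;\mathbb Z_2)=0$. Their topological hypothesis implies that $M$ has one end.

\medskip

We answer both questions in the negative with a single example. Points of $\R^{n+1}$ are written $X=(x,z)\in\R^n\times\R$, the canonical basis is ${\bf e}_1,\ldots,{\bf e}_{n+1}$, and $B_r$ is the ball of radius $r$ about the origin.

\begin{theorem}\label{th:1}
Let $n\geq3$ and let $\Theta(r)$ be any function which tends to $+\infty$ with $r$. There is a connected, properly embedded minimal hypersurface $M\subset\R^{n+1}$, without boundary, such that
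\begin{itemize}
\item[(i)] the closed convex hull of $M$ is a half-space;
\item[(ii)] $M$ has exactly one end;
\item[(iii)] the second fundamental form of $M$ is bounded;
\item[(iv)] ${\rm Vol}(M\cap B_r)\leq\Theta(r)\,r^n$ for all large $r$.
\end{itemize}
\end{theorem}

Property (iv) is optimal.

\begin{theorem}\label{th:2}
A properly immersed minimal hypersurface without boundary, contained in a half-space of $\R^{n+1}$, lies in a slab if and only if $r^{-n}\,{\rm Vol}(M\cap B_r)$ is bounded.
\end{theorem}

The ``only if'' part is the theorem of \cite{CM}, and we prove the converse. Our examples have infinite topology. They do not decide whether the curvature bound can be removed from the half-space theorem of \cite{AM2}.

\medskip

The hypersurface $M$ consists of almost horizontal sheets, numbered $0,1,2,\ldots$ from the bottom, any two consecutive sheets being joined by infinitely many catenoidal necks. Since the $n$-catenoid has finite height, the size of a neck is dictated by the gap which it spans, and the only obstruction to the gluing is a horizontal force on each neck. Necks in the same gap attract each other and necks in adjacent gaps repel each other.

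The difficulty is to keep adding necks to a gap whose width is already fixed. We insert a distant pair of necks in the lowest gap, balance it by the position of a pair in the next gap, and continue upward. The chain is closed by creating two new gaps at the top, where a width is still free. This operation is repeated at larger and larger distances.

\medskip

Balanced configurations of necks between parallel planes come from the work of M. Traizet \cite{Tra1} in $\R^3$. The closest construction to ours is his tower of Costa--Hoffman--Meeks configurations \cite{Tra2}, which has infinitely many catenoidal ends; the device closing our chains is of this kind. In higher dimensions, catenoids have been glued by S. Fakhi and F. Pacard \cite{FP}, and by S. Kaabachi and F. Pacard \cite{KP}, who obtained periodic stacks of hyperplanes. A. Coutant \cite{Cou} treated finite balanced configurations, and Aryan and McWeeney \cite{AM1} constructed improperly embedded examples in a slab. We write the gluing problem as a weakly coupled system, in the spirit of \cite{DKW}, so that the estimates do not depend on the number of necks.

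\medskip

Section 2 contains the facts we need about the $n$-catenoid. In Section 3 we glue any sparse configuration of necks, up to the horizontal forces. Section 4 describes the chains, and Theorem \ref{th:1} is proved in Section 5. Theorem \ref{th:2} is proved in Section 6. Throughout, $c$ denotes a constant depending only on $n$.

\section{The $n$-catenoid and its perturbations}

\subsection{The mean curvature operator}

Fix $n\geq3$ and set
\[
f(r):=\int_1^r\frac{ds}{\sqrt{s^{2n-2}-1}},\qquad d:=\lim_{r\to\infty}f(r)<\infty .
\]
The $n$-catenoid is $C:=\{|z|=f(r)\}$, where $r=|x|\geq1$. We have
\[
d-f(r)\geq \frac{r^{2-n}}{n-2},\qquad f'(r)=r^{1-n}+{\mathcal O}(r^{3-3n}).
\]
Let $\nu$ be the unit normal which tends to $+{\bf e}_{n+1}$ on the upper end and to $-{\bf e}_{n+1}$ on the lower end. Its horizontal components are $\nu_i=-x^i\,r^{-n}$.

Choose a smooth vector field $N$ along $C$, with the symmetries of $C$, such that $N\cdot\nu>0$, $N=\nu$ for $r\leq3/2$, and $N=\pm{\bf e}_{n+1}$ for $r\geq2$. For a small function $w$ on $C$, let $C_w$ be the image of $X\mapsto X+w(X)N(X)$, and let $H(w)$ be its mean curvature, viewed as a function on $C$.

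On the two ends, $w$ gives two functions $w^\pm$ of $x$, defined for $|x|\geq2$. There $C_w$ is the union of the graphs $z=\pm(f+w^\pm)$, and $H(w)^\pm=\cM(f+w^\pm)$, where
\begin{equation}\label{eq:M}
\cM(u):={\rm div}\,\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=\Delta u+{\mathcal A}(\nabla u)\cdot\nabla^2u .
\end{equation}
The matrix valued function ${\mathcal A}$ is smooth and vanishes to second order at $0$. The operator $\cM$ is odd. The linearization of $H$ at $0$ is
\[
Lw=J\big((N\cdot\nu)\,w\big),\qquad J:=\Delta_C+n(n-1)\,r^{-2n}.
\]

Let ${\mathcal C}^{k,1/2}_\mu$ be the space of functions on $C$ for which
\[
\|w\|_{{\mathcal C}^{k,1/2}(\{r\leq4\})}+\sup_{\pm,\ s\geq2}s^{-\mu}\,\|w^\pm(s\,\cdot)\|_{{\mathcal C}^{k,1/2}(\{1\leq|x|\leq2\})}
\]
is finite, and put
\[
\cX:={\mathcal C}^{2,1/2}_{2-n},\qquad \cY:={\mathcal C}^{0,1/2}_{-n-1/2}.
\]
By \eqref{eq:M}, the remainder ${\mathcal Q}(w):=H(w)-Lw$ decays like $r^{2-3n}$ when $w\in\cX$. For $w,w'$ small in $\cX$ it satisfies
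\begin{equation}\label{eq:Q}
\|{\mathcal Q}(w)-{\mathcal Q}(w')\|_{\cY}\leq c\,(\|w\|_{\cX}+\|w'\|_{\cX})\,\|w-w'\|_{\cX}.
\end{equation}

\subsection{Linear analysis}

Fix a smooth function $\zeta(r)\geq0$ on $C$, not identically zero and supported in $\{r\leq3/2\}$. Set $Z:=\zeta\,(\nu_1,\ldots,\nu_n)$. The description of the Jacobi fields in the next proof follows \cite{FP,KP}.

\begin{proposition}\label{pr:lin}
For every $g\in\cY$ there is a unique $(w,\lambda)\in\cX\times\R^n$ such that
\[
Lw=g+\lambda\cdot Z,\qquad\int_Cw\,Z=0 .
\]
The operator ${\mathcal G}:g\mapsto w$ is bounded from $\cY$ to $\cX$.
\end{proposition}

\begin{dem}
On a complete manifold with asymptotically Euclidean ends, the Laplacian is an isomorphism from ${\mathcal C}^{2,1/2}_\mu$ to ${\mathcal C}^{0,1/2}_{\mu-2}$ for $2-n<\mu<0$ (see \cite{Bar,LP}). We take $\mu=-1/2$. The potential of $J$ is a compact perturbation, so $J$ is Fredholm of index $0$.

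We decompose an element of its kernel into spherical harmonics.
\begin{itemize}
\item In degree $0$ the solutions are spanned by $\nu_{n+1}$ and $X\cdot\nu$. Their limits at the two ends are $(1,-1)$ and $(d,d)$, so no nonzero combination decays.
\item In degree $1$ they are spanned by the $\nu_i$ and by the unbounded fields coming from rotations.
\item In degree $\ell\geq2$ a decaying solution has a radial factor of size ${\mathcal O}(r^{2-n-\ell})$. Its quotient by the radial factor $r^{1-n}$ of $\nu_i$ tends to $0$ at both ends. This quotient solves a second order equation whose coefficient of order zero is negative, so it vanishes by the maximum principle.
\end{itemize}
Thus the kernel is spanned by $\nu_1,\ldots,\nu_n$. Integration by parts shows that the range is contained in $\{g:\int_Cg\,\nu_i=0,\ i\leq n\}$, and the two spaces are equal because the index is $0$.

The matrix $\int_C\zeta\,\nu_i\,\nu_k$ is a positive multiple of the identity. Hence there is a unique solution $(w,\lambda)$ with $w\in{\mathcal C}^{2,1/2}_{-1/2}$, and it depends continuously on $g$. On each end, the Euclidean Laplacian of $w^\pm$ is bounded by $c\,\|g\|_{\cY}\,r^{-n-1/2}$. Comparison with multiples of the positive superharmonic function $r^{2-n}-r^{3/2-n}$ gives $|w^\pm|\leq c\,\|g\|_{\cY}\,r^{2-n}$. Schauder estimates then bound $w$ in $\cX$.
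\end{dem}

\section{Parallel hyperplanes joined by sparse necks}

\subsection{Description of the hypersurfaces}

A {\em configuration} consists of numbers $a_j\geq1$ and of at most countable sets $P_j\subset\R^n$, for $1\leq j\leq K$, with $P_j\cap P_{j+1}=\emptyset$. We allow $K=\infty$. An element $p$ of $P_j$ is a {\em neck of level $j$}. Necks of different levels are regarded as distinct. We write
\[
a_p:=a_j,\qquad\tau_p=\tau_j:=a_j^{n-1},
\]
and define the heights
\[
h_0:=0,\qquad m_j:=h_{j-1}+d\,a_j,\qquad h_j:=h_{j-1}+2d\,a_j .
\]
A neck of level $j$ will join the sheets $j-1$ and $j$. The necks attached to the sheet $j$ form the set $\Pi_j:=P_j\cup P_{j+1}$, where $P_0=P_{K+1}=\emptyset$.

Each neck is given a tolerance $\eta_p\in(0,\eta_0]$, and each sheet a number $b_j\geq1$ with $a_p\leq b_j$ for $p\in\Pi_j$. The configuration is {\em sparse} if
\begin{equation}\label{eq:sparse}
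\sigma_j:=\sum_{p,q\in\Pi_j,\ p\neq q}\frac1{\eta_p\,\eta_q\,|p-q|}\leq\e(b_j)\qquad\mbox{for all }j .
\end{equation}
The constant $\eta_0\leq1$ and the function $\e(b)\leq1/(20b)$ depend only on $n$. They will be decreased finitely many times in this section. We denote by $c_j$ constants which depend only on $n$ and $b_j$.

Write $r_p:=|x-p|$. If $p$ is a point of $\Pi_j$ closest to $x$, then $r_q\geq|p-q|/2$ for the other $q\in\Pi_j$. Hence
\begin{equation}\label{eq:near}
\sum_{q\in\Pi_j,\ q\neq p}r_q^{-1}\leq2\,\eta_p\,\sigma_j .
\end{equation}
The same holds with any subset in place of $\Pi_j$.

\medskip

Let $w=(w_p)$ be a family of elements of $\cX$, one for each neck, with
\[
\|w\|_*:=\sup_p\eta_p^{-1}\,\|w_p\|_{\cX}\leq1 .
\]
For $r_p\geq2a_p$ we set
\[
v_p^\pm(x):=a_p\,(f-d+w_p^\pm)\Big(\frac{x-p}{a_p}\Big).
\]
If $\eta_0$ is small, these functions are negative, and for $k=0,1,2$,
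\begin{equation}\label{eq:v}
|\nabla^kv_p^\pm|\leq c\,\tau_p\,r_p^{2-n-k},\qquad
\Big|\nabla v_p^\pm-\tau_p\frac{x-p}{r_p^n}\Big|\leq c\Big(\eta_p+\frac{\tau_p^2}{r_p^{2n-2}}\Big)\frac{\tau_p}{r_p^{n-1}} .
\end{equation}
Put $U_{j,p}:=v_p^+$ for $p\in P_j$ and $U_{j,p}:=-v_p^-$ for $p\in P_{j+1}$. The {\em sheet} $j$ is the graph of
\[
u_j:=h_j+\sum_{p\in\Pi_j}U_{j,p}\qquad\mbox{over}\qquad D_j:=\{x:\ r_p\geq3a_p\ \mbox{for all }p\in\Pi_j\}.
\]
The components of $\R^n\setminus D_j$ are its {\em holes}.

Let $\chi(r)$ be a cutoff function equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$. For $p\in P_j$ write $j^+:=j$ and $j^-:=j-1$. Define $\beta_p$ on $C\cap\{r\leq4\}$ by $\beta_p=0$ for $r\leq2$ and
\[
\beta_p^\pm(x):=\pm\frac{\chi}{a_p}\sum_{q\in\Pi_{j^\pm},\ q\neq p}U_{j^\pm,q}(p+a_px).
\]
The {\em neck piece} of $p$ is $(p,m_j)+a_p\,C_{w_p+\beta_p}$, restricted to $r\leq4$. For $3\leq r\leq4$ it coincides with the sheets $j$ and $j-1$. We denote by $\Sigma(w)$ the union of all sheets and neck pieces.

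\begin{lemma}\label{le:emb}
For a sparse configuration and $\|w\|_*\leq1$, $\Sigma(w)$ is a properly embedded ${\mathcal C}^2$ hypersurface contained in $\{z\geq0\}$. Its second fundamental form and the slopes of its sheets are bounded by $c$. Moreover $u_{j-1}<m_j<u_j$, and the neck pieces of level $j$ lie in $\{h_{j-1}<z<h_j\}$.
\end{lemma}

\begin{dem}
By \eqref{eq:near} and \eqref{eq:v}, the series converge locally uniformly with two derivatives. In $u_j$, the necks other than the closest one contribute at most $c_j\sigma_j$ in ${\mathcal C}^2$ norm. Since $a_p\geq1$, this gives the bounds on the sheets. It also shows that $w_p+\beta_p$ is small. So each neck piece is embedded, has bounded curvature and lies in the stated slab, and its part $\{r<3\}$ lies over the hole of $p$.

The terms of $u_j$ coming from $P_{j+1}$ are positive. Thus $u_0\geq0$, and for $j\geq1$,
\[
u_j\geq h_j+a_j\,(f(3)-d-c\,\eta_0)-c_j\sigma_j>m_j .
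\]
In the same way $u_{j-1}<m_j$. Hence the sheets are pairwise disjoint, and a neck piece of level $j$ can meet only the sheets $j-1$ and $j$, which it does along $3\leq r\leq4$. Two neck pieces lie in disjoint slabs or over disjoint balls. Finally the family of pieces is locally finite, because $m_{j+1}-m_j\geq2d$ and the points of each $\Pi_j$ are uniformly separated.
\end{dem}

\subsection{Nonlinear analysis}

In the rest of this section there are finitely many levels and necks. The interaction of the necks on the sheet $j$ is
\[
I_j:=\cM(u_j)-\sum_{p\in\Pi_j}\cM(U_{j,p}).
\]
We share it among the necks by a partition of unity. Let $\psi$ be a cutoff function equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$, let $\psi_p:=\psi(r_p/a_p)$, and set
\[
\Psi_j:=\sum_{q\in\Pi_j}\eta_q\,r_q^{-n-1},\qquad
\omega_{j,p}:=\psi_p+\Big(1-\sum_{q\in\Pi_j}\psi_q\Big)\frac{\eta_p\,r_p^{-n-1}}{\Psi_j}.
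\]
For $q\neq p$ the function $\omega_{j,p}$ vanishes on $\{r_q\leq4a_q\}$. We extend $\omega_{j,p}I_j$ by zero across these holes.

For $p\in P_j$ define a function $E_p(w)$ on $C$ as follows. On the ends $\{r\geq3\}$,
\[
E_p(w)^\pm(x):=\pm a_p\,(\omega_{j^\pm,p}\,I_{j^\pm})(p+a_px).
\]
On $\{r\leq4\}$,
\[
E_p(w):=H(w_p+\beta_p)-H(w_p)\mp\chi\,a_p\sum_{q\in\Pi_{j^\pm},\ q\neq p}\cM(U_{j^\pm,q})(p+a_px),
\]
where the upper signs are used on the upper half of $C$. For $3\leq r\leq4$ both formulas give $\pm a_pI_{j^\pm}(p+a_px)$. We shall solve the system
\begin{equation}\label{eq:sys}
H(w_p)+E_p(w)=\lambda_p\cdot Z,\qquad\int_Cw_p\,Z=0\qquad\mbox{for all }p,
\end{equation}
with $\lambda_p\in\R^n$.

\begin{lemma}\label{le:sys}
If $w$ solves \eqref{eq:sys}, the sheets of $\Sigma(w)$ are minimal and the neck piece of $p$ has mean curvature $a_p^{-1}\lambda_p\cdot Z$.
\end{lemma}

\begin{dem}
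On $\{r_p\geq3a_p\}$ the equation of $p$ reads $\cM(U_{j,p})=-\omega_{j,p}I_j$. Summing over $p\in\Pi_j$ gives $\cM(u_j)=0$ on $D_j$. The same equation shows that $\cM(U_{j,q})=0$ on $\{r_p\leq4a_p\}$ for $q\neq p$. So on $\{r\leq4\}$ the equation of $p$ reduces to $H(w_p+\beta_p)=\lambda_p\cdot Z$.
\end{dem}

\begin{lemma}\label{le:E}
Let $p\in P_j$ and $\theta_j:=c_{j-1}\sigma_{j-1}+c_j\sigma_j$. If $\|w\|_*\leq1$ and $\|w'\|_*\leq1$, then
\[
\|E_p(w)\|_{\cY}\leq\theta_j\,\eta_p,\qquad
\|E_p(w)-E_p(w')\|_{\cY}\leq\theta_j\,\eta_p\,\|w-w'\|_* .
\]
\end{lemma}

\begin{dem}
We first work on an arbitrary sheet $j$ and write $U_p$ for $U_{j,p}$. For $x\in D_j$, let $|\cdot|_x$ be the ${\mathcal C}^{0,1/2}$ norm on the unit ball about $x$. Then
\[
|\nabla U_p|_x\leq c_j\,r_p^{1-n},\qquad|\nabla^2U_p|_x\leq c_j\,r_p^{-n},\qquad\sum_p|\nabla U_p|_x\leq c_j,
\]
the last bound following from \eqref{eq:near}. By \eqref{eq:M},
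\begin{equation}\label{eq:I}
I_j=\sum_{p\neq q}\Big(\int_0^1d{\mathcal A}\big((1-t)\nabla U_q+t\nabla u_j\big)[\nabla U_p]\,dt\Big)\cdot\nabla^2U_q .
\end{equation}
Therefore $|I_j|_x\leq c_j\sum_{p\neq q}r_p^{1-n}r_q^{-n}$.

Let $r_-$ and $r_+$ be the smaller and the larger of $r_p$ and $r_q$. Since $n\geq3$ and $r_+\geq\max(1,|p-q|/2)$,
\[
r_p^{1-n}\,r_q^{-n}\leq r_-^{-n-1}\,r_+^{2-n}\leq\frac{2\,\Psi_j}{\eta_p\,\eta_q\,|p-q|}.
\]
It follows that $|I_j|_x\leq c_j\,\sigma_j\,\Psi_j(x)$.

The logarithmic derivatives of $r_p^{-n-1}$ and $\Psi_j$ are bounded by $c$. Where $r_p\leq6a_p$, \eqref{eq:near} gives $\Psi_j\leq c_j\,\eta_p\,r_p^{-n-1}$. Hence $|\omega_{j,p}|_x\leq c_j\,\eta_p\,r_p^{-n-1}/\Psi_j(x)$, and
\[
|\omega_{j,p}\,I_j|_x\leq c_j\,\sigma_j\,\eta_p\,r_p^{-n-1}.
\]
Passing from H\"older norms on unit balls to scale invariant H\"older norms costs at most a factor $r_p^{1/2}$. This is what the weight of $\cY$ allows, so the first estimate holds on the ends.

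On $\{r_p\leq4a_p\}$, the ${\mathcal C}^{2,1/2}$ norms of the $U_q$, $q\neq p$, have sum at most $c_j\sigma_j\eta_p$, by \eqref{eq:near}. Using this on both sheets adjacent to a neck $p\in P_j$, we bound $\beta_p$ and the last term of $E_p$ by $\theta_j\eta_p$. The identity
\begin{equation}\label{eq:core}
H(w_p+\beta_p)-H(w_p)=\int_0^1dH(w_p+t\beta_p)\,\beta_p\,dt
\end{equation}
gives the first estimate on $\{r\leq4\}$.

When $w$ is replaced by $w'$, the change of each $U_q$ obeys the bounds used above for $U_q$, multiplied by $\|w-w'\|_*$. The factors $d{\mathcal A}$ and $dH$ in \eqref{eq:I} and \eqref{eq:core} change by at most $c_j\|w-w'\|_*$ and $c\,\|w-w'\|_*$ respectively. The same computation therefore gives the second estimate.
\end{dem}

\begin{proposition}\label{pr:glue}
For every finite sparse configuration, \eqref{eq:sys} has a unique solution with $\|w\|_*\leq1$. For fixed $\eta_p$ and $b_j$, it depends continuously, in ${\mathcal C}^2_{loc}$, on the sizes and positions of the necks. The hypersurface $\Sigma(w)$ is invariant under every element of $O(n)$ which preserves the sets $P_j$ and the tolerances.
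\end{proposition}

\begin{dem}
By Proposition \ref{pr:lin}, the system is equivalent to
\[
w_p=-{\mathcal G}\big({\mathcal Q}(w_p)+E_p(w)\big)\qquad\mbox{for all }p .
\]
By \eqref{eq:Q} and Lemma \ref{le:E}, on the ball $\|w\|_*\leq1$ the right hand side has norm and Lipschitz constant at most $c\,(\eta_0+\max_j\theta_j)$. This is less than $1/2$ when $\eta_0$ and $\e(b)$ are small, so there is a unique fixed point.

Invariance follows from uniqueness. If a sequence of configurations converges, any subsequence of the solutions has a further subsequence which converges in ${\mathcal C}^2_{loc}$. The limit solves \eqref{eq:sys} and satisfies $\|w\|_*\leq1$, so continuity also follows from uniqueness.
\end{dem}

\subsection{The force on a neck}

Let $w$ be this solution and $p\in P_j$. Let $B$ be a closed ball about $p$, of radius larger than $4a_p$, which meets no other hole of the sheets $j-1$ and $j$. Let $\xi$ be its outer normal and $W_i:=\sqrt{1+|\nabla u_i|^2}$. The {\em force} on $p$ is
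\begin{equation}\label{eq:F}
F_p:=\sum_{i=j-1}^{j}\int_{\partial B}\Big(W_i\,\xi-\frac{\xi\cdot\nabla u_i}{W_i}\,\nabla u_i\Big)\in\R^n .
\end{equation}

\begin{lemma}\label{le:F}
The force does not depend on $B$. If all forces vanish, $\Sigma(w)$ is minimal.
\end{lemma}

\begin{dem}
Consider the union of the neck piece of $p$ and of the parts of the two adjacent sheets over $B$. The vector $F_p$ is the horizontal part of the integral of its outer conormal. By the divergence theorem, it is the horizontal part of the integral of its mean curvature vector. By Lemma \ref{le:sys},
\[
F_p=\tau_p\Big(\Big(\int_C\zeta\,\nu_1^2\Big)\,{\rm Id}+{\mathcal O}(\eta_0)\Big)\lambda_p .
\]
For $\eta_0$ small the matrix is invertible, so $F_p=0$ implies $\lambda_p=0$.
\end{dem}

\section{Chains of necks}

As we shall verify in Section 5, $F_p/(\tau_p\,|S^{n-1}|)$ is close to
\begin{equation}\label{eq:model}
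\sum_{q\in P_{j-1}\cup P_{j+1}}\tau_q\,\frac{p-q}{|p-q|^n}-2\sum_{q\in P_j,\ q\neq p}\tau_q\,\frac{p-q}{|p-q|^n}.
\end{equation}
This section deals only with this model.

\subsection{The action of a pair of necks}

If $|q|=\alpha|p|$, the quantity
\[
|p|^{n-2}\,p\cdot\Big(\frac{p-q}{|p-q|^n}+\frac{p+q}{|p+q|^n}\Big)
\]
is equal to
\[
\Phi(\alpha):=\frac{1-\alpha}{|1-\alpha|^n}+(1+\alpha)^{1-n}\qquad\mbox{or}\qquad\Phi_\perp(\alpha):=2\,(1+\alpha^2)^{-n/2},
\]
according as $q$ is parallel or orthogonal to $p$. Since $\Phi'>0$, the function $\Phi$ is a homeomorphism from $(0,1)$ to $(2,\infty)$ and from $(1,\infty)$ to $(-\infty,0)$. The function $\Phi_\perp$ is a homeomorphism from $(0,\infty)$ to $(0,2)$. We set
\[
\kappa:=2^{2-n}\leq1/2 .
\]

\begin{lemma}\label{le:phi}
The following estimates hold.
\begin{itemize}
\item[(a)] If $\alpha<1$, then $|\Phi(1/\alpha)|\leq\Phi(\alpha)$.
\item[(b)] If $\alpha>1$ and $\Phi(\alpha)\leq-1$, then $|\Phi(1/\alpha)|\leq2^{n-1}(|\Phi(\alpha)|+2)$.
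\item[(c)] If $\alpha<1$ and $\Phi(\alpha)\geq2^n-1$, then $\Phi(1/\alpha)\leq-2+\frac32\kappa$.
\end{itemize}
\end{lemma}

\begin{dem}
For $\alpha<1$ we have
\[
\Phi(1/\alpha)=-\alpha^{n-1}(1-\alpha)^{1-n}+\alpha^{n-1}(1+\alpha)^{1-n},
\]
which gives (a). In case (c), $(1-\alpha)^{1-n}\geq2^n-2=2^{n-1}(2-\kappa)$, so $\alpha\geq1/2$. The first term is then at most $-2+\kappa$ and the second is at most $\kappa/2$.

In case (b), $(\alpha-1)^{1-n}=|\Phi(\alpha)|+(1+\alpha)^{1-n}\geq1$, so $\alpha\leq2$. It remains to use $\Phi(1/\alpha)=\alpha^{n-1}\big((\alpha-1)^{1-n}+(\alpha+1)^{1-n}\big)$.
\end{dem}

\subsection{The configurations}

Let $\Lambda>2^n$ be a constant to be chosen, and fix any sequence with
\begin{equation}\label{eq:T}
T_1\geq2/\kappa,\qquad T_{i+1}\geq\Lambda\,T_i .
\end{equation}
The sizes of the necks are given by
\[
\tau_{2i-1}=T_i,\qquad\tau_{2i}=t_i\,T_i,\qquad\mbox{where}\quad|t_i-\kappa|\leq2^{-n-2}\kappa .
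\]
Then $a_j\geq1$, and we may take $b_j:=T_{j+1}^{1/(n-1)}$.

The necks are introduced in stages. The {\em stage} $s\geq1$ has a scale $R_s>0$ and consists of
\begin{itemize}
\item the pair $\pm R_s\,\rho_{s,j}\,{\bf e}_1$ at each level $j$ with $1\leq j\leq2s-2$;
\item the pair $\pm R_s\,\rho_{s,2s-1}\,{\bf e}_2$ at the level $2s-1$;
\item one neck at the origin, at the level $2s$.
\end{itemize}
Here $\rho_{s,1}=1$ and $\rho_{s,j+1}=\alpha_{s,j}\,\rho_{s,j}$.

The stage $s$ has $2s-1$ parameters $y_{s,j}$, which determine the ratios $\alpha_{s,j}$ and the number $t_s$. Each parameter ranges over a compact interval. With $k:=s-i$, they are defined as follows.
\begin{enumerate}
\item[(1)] For $j=2i-1$ and $k\geq1$: $\alpha_{s,j}<1$ and $y_{s,j}=\Phi(\alpha_{s,j})$, with
\[
|y_{s,j}-(2^n-2)k-2|\leq k .
\]
\item[(2)] For $j=2i$ and $k\geq2$: $\alpha_{s,j}>1$ and $y_{s,j}=\Phi(\alpha_{s,j})$, with
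\[
|y_{s,j}+2(k-1)|\leq k-1 .
\]
\item[(3)] For $j=2s-2$: $y_{s,j}=(T_s/T_{s-1})\,\Phi_\perp(\alpha_{s,j})$, with $\kappa/8\leq y_{s,j}\leq2^{n+1}$.
\item[(4)] For $j=2s-1$: $y_{s,j}=t_s$, with $|y_{s,j}-\kappa|\leq2^{-n-2}\kappa$.
\end{enumerate}
For fixed $s$, the $\rho_{s,j}$ stay in a compact subset of $(0,\infty)$. Necks of the stage $s$ which belong to a common sheet stay at a distance at least a fixed multiple of $R_s$.

Seen from the scale $R_s$, the earlier stages will be concentrated at the origin. Let $Q_{s,j}$ be the sum of the $\tau_q$ over the necks of level $j$ which belong to an earlier stage or are the central neck of the stage $s$. Then $Q_{s,0}=Q_{s,2s-1}=0$, $Q_{s,2s}=t_sT_s$, and for $k=s-i\geq1$,
\[
Q_{s,2i-1}=2k\,T_i,\qquad Q_{s,2i}=(2k-1)\,t_i\,T_i .
\]

Let $p$ belong to the pair of stage $s$ and level $j$. In \eqref{eq:model}, move the earlier necks to the origin and discard the later ones. The scalar product of the result with $|p|^{n-2}p$ is
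\begin{equation}\label{eq:G}
\begin{split}
G_{s,j}:={}&Q_{s,j-1}+Q_{s,j+1}-2Q_{s,j}-\kappa\,\tau_j\\
&+\tau_{j-1}\,\Phi(1/\alpha_{s,j-1})+\tau_{j+1}\,\Phi(\alpha_{s,j}).
\end{split}
\end{equation}
The term $-\kappa\tau_j$ comes from the neck $-p$. In the terms involving $\alpha_{s,2s-2}$, the function $\Phi$ is to be replaced by $\Phi_\perp$. Terms involving $\alpha_{s,0}$ or $\alpha_{s,2s-1}$ are absent. Finally we put
\[
\bar Q_{s,j}:=Q_{s,j-1}+Q_{s,j}+Q_{s,j+1}\geq1 .
\]

\begin{proposition}\label{pr:faces}
There are $\Lambda$ and $\gamma>0$, depending only on $n$, with the following property. Whatever the values of the other parameters, $G_{s,j}\leq-\gamma\,\bar Q_{s,j}$ when $y_{s,j}$ is the left endpoint of its interval, and $G_{s,j}\geq\gamma\,\bar Q_{s,j}$ when it is the right endpoint.
\end{proposition}

\begin{dem}
We write $y=y_{s,j}$ and go through the four cases.

In case (1), the terms of level $j-1$ are ${\mathcal O}(k\,T_i/\Lambda)$, by Lemma \ref{le:phi}(b). Hence
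\begin{align*}
G_{s,j}/T_i&=(2k-1)\,t_i-4k-\kappa+t_i\,y+{\mathcal O}(k/\Lambda)\\
&=\kappa\,\big(y-(2^n-2)k-2\big)+(t_i-\kappa)(2k-1+y)+{\mathcal O}(k/\Lambda).
\end{align*}
At the endpoints the first term is $\pm\kappa k$. The second is at most $\kappa k/2$ in absolute value, since $0\leq2k-1+y\leq2^{n+1}k$. Moreover $\bar Q_{s,j}\leq c\,k\,T_i$.

In case (2), Lemma \ref{le:phi}(a) gives
\[
G_{s,j}/T_{i+1}=2(k-1)+y+{\mathcal O}(k/\Lambda).
\]
At the endpoints $2(k-1)+y=\pm(k-1)$, and $k-1\geq k/2$. Moreover $\bar Q_{s,j}\leq c\,k\,T_{i+1}$.

In case (3) we have exactly
\[
G_{s,j}/T_{s-1}=y-\Gamma,\qquad\Gamma:=(2+\kappa)\,t_{s-1}-2-\Phi(1/\alpha_{s,2s-3}).
\]
By (1) with $k=1$, $\Phi(\alpha_{s,2s-3})$ lies in $[2^n-1,2^n+1]$. Since $t_{s-1}\geq7\kappa/8$, Lemma \ref{le:phi}(c) gives $\Gamma\geq\kappa/4$. Since $(2+\kappa)\,t_{s-1}\leq2$, Lemma \ref{le:phi}(a) gives $\Gamma\leq2^n+1$. So $y-\Gamma\leq-\kappa/8$ at the left endpoint and $y-\Gamma\geq1$ at the right endpoint. Moreover $\bar Q_{s,j}\leq3\,T_{s-1}$.

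In case (4), $G_{s,j}/T_s=y-\kappa+{\mathcal O}(1/\Lambda)$ and $\bar Q_{s,j}\leq2\,T_s$.

In each case the conclusion follows once $\Lambda$ is large enough.
\end{dem}

It is essential that $\gamma$ does not depend on $s$. The gluing error made at one stage persists at all later stages, and it has to stay below this margin.

\section{The infinite connected sum}

\subsection{Choice of the scales}

All necks of the stage $s$ are given the same tolerance $\eta_s$.

\begin{proposition}\label{pr:scales}
The sequences $\eta_s$ and $R_s$ can be chosen so that the following holds for every $\bar s\geq1$ and all values of the parameters. The configuration formed by the first $\bar s$ stages is sparse. Moreover, if $p$ belongs to its pair of stage $s$ and level $j$, then
\begin{equation}\label{eq:approx}
\Big|\frac{|p|^{n-2}\,p\cdot F_p}{\tau_j\,|S^{n-1}|}-G_{s,j}\Big|<\gamma\,\bar Q_{s,j}.
\end{equation}
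\end{proposition}

\begin{dem}
Let $\eta\in(0,\eta_0]$ be a constant, depending only on $n$, which is fixed below. We proceed by induction on $s$. We first choose a small number $\delta_s$, then set $\eta_s:=\min(\eta,\delta_s^n)$, and then choose $R_s$ large.

Constants $C_s$ depend only on $n$, $s$ and $T_1,\ldots,T_s$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $R_s\to\infty$, all previous choices being fixed. All estimates are uniform in the parameters and in $\bar s$.

\medskip

{\em Sparseness.} Let $p\neq q$ be necks of a common sheet, the later of which belongs to the stage $s$. The central neck of this stage shares no sheet with an earlier neck. Therefore $|p-q|\geq R_s/C_s$ for $R_s$ large. There are finitely many such couples, and only the sheets $j\leq2s$ are concerned. We take $R_s$ so large that they contribute at most $2^{-s}\e(b_j)$ to $\sigma_j$. This gives \eqref{eq:sparse}.

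\medskip

{\em Later stages.} We compute $F_p$ on the ball $B$ of radius $\delta_sR_s$ about $p$. For $\delta_s\leq1/C_s$ and $R_s$ large, this ball meets no other hole of the first $s$ stages in the sheets $j-1$ and $j$, and it lies in $\{|x|\geq|p|/2\}$.

The central neck of a stage $s'>s$ is not attached to these sheets. When we choose $R_{s'}$, we also require, for each of the finitely many $s<s'$, that the holes of the pairs of stage $s'$ miss all such balls $B$, and that
\[
\sum_q|\nabla v_q^\pm|\leq2^{-s'}\,\delta_s\,R_s^{1-n}\qquad\mbox{on }B,
\]
where $q$ runs over these pairs. This is possible by \eqref{eq:v}.

\medskip

{\em Expansion of the force.} Write $\delta=\delta_s$ and $R=R_s$. On $\partial B$ define $V^\pm$ by
\[
\nabla u_{j^\pm}=\pm\,\tau_j\,(\delta R)^{1-n}\,\xi+V^\pm .
\]
Let $V_0^\pm$ be the constant vectors
\begin{align*}
V_0^+&:=\sum_{q\in P_j,\ q\neq p}\tau_q\frac{p-q}{|p-q|^n}-\sum_{q\in P_{j+1}}\tau_q\frac{p-q}{|p-q|^n},\\
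V_0^-&:=\sum_{q\in P_{j-1}}\tau_q\frac{p-q}{|p-q|^n}-\sum_{q\in P_j,\ q\neq p}\tau_q\frac{p-q}{|p-q|^n},
\end{align*}
in which the earlier necks are moved to the origin and the later ones are discarded. Thus $|V_0^\pm|\leq C_sR^{1-n}$ and
\[
|p|^{n-2}\,p\cdot(V_0^--V_0^+)=G_{s,j}.
\]
By \eqref{eq:v}, the contributions to $|p|^{n-1}|V^\pm-V_0^\pm|$ are bounded as follows:
\begin{itemize}
\item the neck $p$ itself gives $C_s\,\eta_s\,\delta^{1-n}+o(1)$;
\item the other necks of the stage $s$ give $C_s\,(\eta_s+\delta)+o(1)$;
\item the earlier necks give $c\,\eta\,\bar Q_{s,j}+C_s\,\delta+o(1)$;
\item the later necks give $C_s\,\delta$.
\end{itemize}
Since $\eta_s\leq\delta^n$, we obtain
\begin{equation}\label{eq:V}
|p|^{n-1}\,|V^\pm-V_0^\pm|\leq c\,\eta\,\bar Q_{s,j}+C_s\,\delta+o(1).
\end{equation}

When $\nabla u=\beta\,\xi+V$ is small, with $\beta$ a constant, the integrand of \eqref{eq:F} equals
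\[
\big(1-\tfrac12\beta^2\big)\,\xi-\beta\,V+{\mathcal O}\big(|V|^2+|\nabla u|^4\big).
\]
The first term has integral zero. Summed over the two sheets, the second gives $\tau_j|S^{n-1}|$ times the mean value of $V^--V^+$ on $\partial B$. After integration and multiplication by $|p|^{n-1}$, the remainder is at most $C_s\,\delta^{n-1}+o(1)$. By \eqref{eq:V}, the left hand side of \eqref{eq:approx} is therefore at most
\[
c\,\eta\,\bar Q_{s,j}+C_s\,\delta_s+o(1).
\]
We fix $\eta$ so that $c\,\eta\leq\gamma/3$, then $\delta_s$ so that $C_s\delta_s\leq\gamma/3$, and finally $R_s$ so that the last term is less than $\gamma/3$. Since $\bar Q_{s,j}\geq1$, this proves \eqref{eq:approx}.
\end{dem}

\subsection{Proof of Theorem \ref{th:1}}

We use the Poincar\'e--Miranda theorem \cite{Mir}: a continuous map from a product of $m$ compact intervals to $\R^m$ has a zero if, for each $i$, its $i$-th component is negative on one $i$-th face and positive on the opposite face.

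Fix $\bar s$. To the parameters $(y_{s,j})_{s\leq\bar s}$ we associate the numbers $p\cdot F_p$, one for each pair. This map is continuous by Proposition \ref{pr:glue}. It satisfies the sign conditions by Propositions \ref{pr:faces} and \ref{pr:scales}. Hence it has a zero.

The hypersurface is invariant under the reflections $x^i\mapsto-x^i$. So $F_p$ is parallel to $p$, $F_{-p}=-F_p$, and the force on each central neck vanishes. At a zero of the map all forces thus vanish, and by Lemma \ref{le:F} we obtain a minimal hypersurface $M_{\bar s}$.

We now let $\bar s\to\infty$. Along a diagonal subsequence, every parameter $y_{s,j}$ converges and every $w_p$ converges in ${\mathcal C}^2_{loc}$. The limit configuration is sparse and the limit family satisfies $\|w\|_*\leq1$. The stage $s$ contributes at most $2^{-s}$ to $\sigma_j$, so by \eqref{eq:v} the tails of the series defining $u_j$ and $\beta_p$ are small in ${\mathcal C}^2_{loc}$, uniformly in $\bar s$. Therefore the sheets and neck pieces of $M_{\bar s}$ converge in ${\mathcal C}^2_{loc}$ to those of
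\[
M:=\Sigma(w).
\]
Thus $M$ is minimal, and hence smooth. By Lemma \ref{le:emb} it is properly embedded, lies in $\{z\geq0\}$ and satisfies (iii). It is connected because every level contains a neck.

\medskip

{\em The convex hull.} The sheet $0$ has bounded height, and every point of $\R^n$ is within distance $3a_1$ of $D_0$. So an affine function which is nonnegative on $M$ depends only on $z$. Since $z$ is bounded below and unbounded above on $M$, the closed convex hull is $\{z\geq\inf_Mz\}$. This is (i).

\medskip

{\em The number of ends.} Fix an integer $j_0$. The holes of levels at most $j_0+1$ have bounded radii, and $\sum_{p\neq0}1/|p|$ over their centers is finite. Hence there are arbitrarily large $R$ such that the sphere $|x|=R$ meets none of their closures.

Let ${\mathcal K}$ be the union of the parts over $\{|x|\leq R\}$ of the sheets $0,\ldots,j_0$ and of the parts $\{r\leq3\}$ of the neck pieces of levels at most $j_0+1$ centered in this ball. These compact sets exhaust $M$. What remains of each sheet in $M\setminus{\mathcal K}$ is connected. Every level contains necks arbitrarily far from the origin, so consecutive sheets are still joined in $M\setminus{\mathcal K}$. Thus $M\setminus{\mathcal K}$ is connected, which is (ii).

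\medskip

{\em The volume growth.} Each sheet has volume at most $c\,r^n$ in $B_r$. Each neck piece of level $j$ has volume at most $c\min(r,a_j)^n$ in $B_r$. At most $c\max(1,r/a_j)^n$ of these pieces meet $B_r$, since their centers are at least $20a_j$ apart. So each level also contributes at most $c\,r^n$.

For $j\geq2i+1$, the sheet $j$ and the necks of level $j$ lie above the height $h_{2i}\geq r_i:=2d\,T_i^{1/(n-1)}$. Consequently
\[
{\rm Vol}(M\cap B_r)\leq c\,\big(1+\#\{i:\ r_i<r\}\big)\,r^n .
\]
The constant $c$ does not depend on the sequence $T_i$, which is subject only to \eqref{eq:T}. We choose this sequence at the outset so that $\Theta(r)\geq c\,(1+i)$ for $r\geq r_i$. This gives (iv). \hfill$\Box$

\begin{remark}
One may keep at each stage only the central neck and the pair of level $2s-1$. Only case (4) of Proposition \ref{pr:faces} is then needed. The same proof gives a hypersurface which satisfies (i), (iii) and (iv), and which has infinitely many hyperplanar ends and exactly one limit end.
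\end{remark}

\section{Euclidean volume growth in a half-space}

We prove the ``if'' part of Theorem \ref{th:2}. Assume that $M\subset\{z\geq0\}$ and that ${\rm Vol}(M\cap B_r)\leq V\,r^n$. After a translation we may assume that $z\geq1$ on $M$.

We use the monotonicity formula for harmonic functions on a minimal submanifold \cite{CMbook}. If $u$ is harmonic on $M$ and $r<r'$, then
\begin{equation}\label{eq:mono}
\frac1{r'^{\,n}}\int_{M\cap B_{r'}}u-\frac1{r^n}\int_{M\cap B_r}u=\int_{M\cap(B_{r'}\setminus B_r)}u\,\frac{|X^\perp|^2}{|X|^{n+2}} .
\end{equation}
If moreover $u\geq0$, the same formula centered at $X\in M$ bounds $u(X)$ by $c\,r^{-n}$ times the integral of $u$ over the ball of radius $r$ about $X$.

Set
\[
A_k:=2^{-kn}\int_{M\cap B_{2^k}}z,\qquad
e_k:=\int_{M\cap(B_{2^{k+1}}\setminus B_{2^k})}\frac{|X^\perp|^2}{|X|^{n+2}} .
\]
The volume bound gives $A_k\leq V\,2^k$, and \eqref{eq:mono} with $u=1$ gives $\sum_ke_k<\infty$. The function $z$ is positive and harmonic, so
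\begin{equation}\label{eq:sup}
\sup_{M\cap B_{2^{k+1}}}z\leq c\,A_{k+2}.
\end{equation}
Formula \eqref{eq:mono} with $u=z$ then yields
\begin{equation}\label{eq:rec}
A_{k+1}-A_k\leq c\,e_k\,A_{k+2}.
\end{equation}

Choose $k_0$ such that $A_{k_0}>0$ and $c\,e_k\leq1/16$ for $k\geq k_0$. Suppose that $A_{k+1}\geq4A_k$ for some $k\geq k_0$. Then \eqref{eq:rec} gives $A_{k+2}\geq12A_{k+1}$. By induction the sequence grows at least like $4^k$, which contradicts $A_k\leq V\,2^k$.

Hence $A_{k+1}<4A_k$ for all $k\geq k_0$, and \eqref{eq:rec} becomes
\[
A_{k+1}\leq(1+16\,c\,e_k)\,A_k .
\]
Since $\sum_ke_k$ is finite, the sequence $A_k$ is bounded. By \eqref{eq:sup}, $z$ is bounded on $M$, so $M$ lies in a slab. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AM1} S. Aryan and A. D. McWeeney, {\em On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

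\bibitem{AM2} S. Aryan and A. D. McWeeney, {\em Topological half-space theorems for minimal hypersurfaces in $\R^4$}, arXiv:2607.05755.

\bibitem{Bar} R. Bartnik, {\em The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. {\bf 39} (1986), 661--693.

\bibitem{CMbook} T. H. Colding and W. P. Minicozzi II, {\em A course in minimal surfaces}, Graduate Studies in Mathematics 121, Amer. Math. Soc. (2011).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, {\em Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{Cou} A. Coutant, {\em D\'eformation et rigidit\'e des hypersurfaces minimales}, PhD thesis, Universit\'e Paris-Est (2012).

\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, {\em Concentration on curves for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. {\bf 60} (2007), 113--146.

\bibitem{FP} S. Fakhi and F. Pacard, {\em Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math. {\bf 103} (2000), 465--512.

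\bibitem{HM} D. Hoffman and W. H. Meeks III, {\em The strong halfspace theorem for minimal surfaces}, Invent. Math. {\bf 101} (1990), 373--377.

\bibitem{KP} S. Kaabachi and F. Pacard, {\em Riemann minimal surfaces in higher dimensions}, J. Inst. Math. Jussieu {\bf 6} (2007), 613--637.

\bibitem{LP} J. M. Lee and T. H. Parker, {\em The Yamabe problem}, Bull. Amer. Math. Soc. {\bf 17} (1987), 37--91.

\bibitem{Mir} C. Miranda, {\em Un'osservazione su un teorema di Brouwer}, Boll. Un. Mat. Ital. (2) {\bf 3} (1940), 5--7.

\bibitem{Tra1} M. Traizet, {\em An embedded minimal surface with no symmetries}, J. Differential Geom. {\bf 60} (2002), 103--153.

\bibitem{Tra2} M. Traizet, {\em A minimal surface with unbounded curvature}, arXiv:1006.3389.

\end{thebibliography}
\end{document}
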